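\documentclass[reqno]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{dsfont}
\usepackage{enumerate}
\allowdisplaybreaks

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{conj*}{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathds{Z}}
\newcommand{\R}{\mathds{R}}
\newcommand{\T}{\mathds{T}}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\p}{\partial}
\newcommand{\A}{\mathcal{A}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\htop}{h_{\mathrm{top}}}

\begin{document}

\title[Symmetry or chaos for weak magnetic fields]{Symmetry or chaos for weak magnetic fields on the two-torus}
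\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study magnetic systems with non-zero flux on the two-torus at high speed. For flat metrics we prove a dichotomy: either the magnetic field depends on a single linear coordinate, or at every large speed $s$ the flow has topological entropy at least $c\log s$, exponentially many contractible periodic orbits, and orbits escaping in every direction. For arbitrary metrics the second alternative holds as soon as two rational directions satisfy an explicit condition. As a consequence, we determine all magnetic systems on the two-torus which trap all their orbits, or are Zoll, at arbitrarily large speeds.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The setting}
Let $\T^2=\R^2/\Lambda$ be an oriented two-torus carrying a magnetic system $(g,b)$, that is, a smooth Riemannian metric $g$ and a smooth function $b$. The magnetic geodesics of $(g,b)$ are the solutions of
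\begin{equation}\label{e:ODE}
\nabla_{\dot\gamma}\dot\gamma=b(\gamma)\dot\gamma^\perp .
\end{equation}
Those with speed $s>0$ are the curves of geodesic curvature $b/s$, and their tangent lifts define a flow $\Phi_s$ on the bundle of vectors of length $s$. We write $\mu$ for the area form and call $\int_{\T^2}b\mu$ the \textit{flux}. Every nowhere vanishing field has non-zero flux.

At low speed the motion is remarkably regular. Asselle and Benedetti \cite{AB21} proved that every system on $\T^2$ with $b\not\equiv0$ has trapping regions and infinitely many periodic orbits for all small $s$. The trapping is produced by KAM tori, and no symmetry is needed. If $(g,b)$ is invariant under a circle action, then the flow is integrable at all speeds. This leads to a basic question: \textit{can regular motion persist up to arbitrarily large speeds in the absence of a symmetry?} Versions of it have been raised for integrable systems by Agapov, Bialy and Mironov \cite{ABM17}, and for Zoll systems, whose orbits are all closed, by Asselle and Lange \cite{AL20} and by Asselle and Benedetti \cite{AB22}.

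We address this question for systems with non-zero flux. Their high speed regime is not a small perturbation of the geodesic flow: over a length of order $s$ the field turns the velocity through all directions. We will see that this almost always produces the following behavior.

\begin{dfn}\label{d:chaos}
A magnetic system on $\T^2$ is \textit{chaotic at high speed} if there are $c,s_*>0$ such that for every $s\geq s_*$ the following holds:
\begin{enumerate}
\item the topological entropy satisfies $\htop(\Phi_s)\geq c\log s$;
\item the number $P_s(T)$ of contractible periodic orbits with speed $s$ and period at most $T$ satisfies $\liminf_{T\to\infty}\frac1T\log P_s(T)\geq c\log s$;
\item every straight line in $\R^2$ is at finite Hausdorff distance from the lift of some magnetic geodesic with speed $s$.
\end{enumerate}
\end{dfn}

\subsection{The results}
For flat metrics, that is, for periodic magnetic fields in the Euclidean plane, the answer is complete.

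\begin{thm}\label{t:flat}
Let $(g,b)$ be a magnetic system on $\T^2$ with $g$ flat and non-zero flux. Exactly one of the following statements holds:
\begin{enumerate}[(i)]
\item $b$ is a function of one linear coordinate, and $\htop(\Phi_s)=0$ for all $s>0$;
\item $(g,b)$ is chaotic at high speed.
\end{enumerate}
\end{thm}

\begin{rmk}
There is no genericity, smallness or analyticity assumption in Theorem~\ref{t:flat}, and $b$ may change sign. If the data are real-analytic, then an energy level with positive entropy contains a horseshoe \cite{Kat80}, and hence has no non-constant real-analytic first integral \cite{Mos73}. Thus in case (ii) every sufficiently high level is non-integrable.\qed
\end{rmk}

To treat general metrics, let $k\in\Lambda=H_1(\T^2;\Z)$ be primitive and let $\M_k\subset\T^2$ be the union of the shortest closed geodesics in the class $k$. We say that $k$ has a \textit{gap} if $\M_k\neq\T^2$. If there is no gap, these geodesics foliate $\T^2$. Each leaf $\gamma$ then carries a periodic Jacobi field $h\dot\gamma^\perp$ with $h>0$, unique up to a constant factor, and we set
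\begin{equation}\label{e:I}
I(\gamma):=\Big(\int_\gamma bh\Big)\Big(\int_\gamma h^{-2}\Big)^{1/2}.
\end{equation}
The integrals are taken with respect to arc-length, and $I(\gamma)$ does not depend on the factor.

\begin{dfn}
A primitive class $k$ is \textit{pinning} if it has a gap, or if it has no gap and $I$ is not constant on the set of leaves.
\end{dfn}

The following is our main result.

\begin{thm}\label{t:main}
A magnetic system on $\T^2$ with non-zero flux and two linearly independent pinning classes is chaotic at high speed.
\end{thm}

The hypothesis is easy to check and can only fail in very special situations.

\begin{cor}\label{c:ex}
A magnetic system $(g,b)$ with non-zero flux is chaotic at high speed in each of the following cases:
\begin{enumerate}[(i)]
\item $g=(\lambda_1(x)+\lambda_2(y))(\diff x^2+\diff y^2)$ is a Liouville metric on a rectangular torus, with $\lambda_1$ and $\lambda_2$ non-constant;
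\item $g$ is not flat and has an isometry whose action on $H_1(\T^2;\R)$ has no real eigenvalue, for instance a rotation of order three or four;
\item $g$ is arbitrary and $b$ lies outside two closed linear subspaces of infinite codimension in $C^\infty(\T^2)$, which depend only on $g$.
\end{enumerate}
\end{cor}

Our last theorem shows that complete trapping at high speed is rigid. It makes no assumption on the metric or on the flux. We denote by $J_1$ the Bessel function of order one.

\begin{thm}\label{t:trap}
Let $(g,b)$ be a magnetic system on $\T^2$, and let $S$ be the set of speeds at which all magnetic geodesics lift to bounded curves in $\R^2$. If $S$ is unbounded, then $g$ is flat and $b=b(x)$ is a nowhere vanishing function of one Euclidean coordinate. For such a system all orbits with speed in $S$ are closed, and
\[
S=\{s>0\ |\ J_1(\omega s)=0\ \text{ for all }\omega\in\Omega\},
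\]
where $\Omega$ is the set of non-zero frequencies of the periodic function $(\psi^{-1})'$ and $\psi$ is a primitive of $b$. In particular, $S$ contains all large speeds if and only if $g$ is flat and $b$ is a non-zero constant.
\end{thm}

The mechanism behind Theorem~\ref{t:main} is easiest to see for a flat metric. An orbit is then close to a circle with radius of order $s$. Each time it becomes tangent to a pinning direction, its center is displaced in that direction by an amount of order $\sqrt s$, which depends periodically on the transverse position. Two such shears resemble a standard map near the anti-integrable limit \cite{AA90}. This picture does not give a proof, since infinitely many other directions cause displacements of the same order, and since for a general metric there is no normal form to start from.

We argue variationally instead, using constrained minimization in the spirit of Mather \cite{Mat93}. We prescribe a sequence of large rectangles with sides in the two pinning directions, and minimize the action among curves whose successive turns are inscribed in them up to a unit error. A side can be moved by one lattice step at a cost $o(s^{-1/2})$, by inserting or deleting one period of the curve near each of the two adjacent sides. On the other hand, the action of a curve which saturates a constraint can be lowered by an amount of order $s^{-1/2}$. Hence no constraint is active. The other directions never have to be analyzed.

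Let us compare these statements with earlier work. It is suggested in \cite{ABM17} that the symmetric systems are the only magnetic flows on $\T^2$ with $b\not\equiv0$ which are integrable on all energy levels. This was proved for integrals which are quadratic in the momenta in \cite{ABM17,Tai16}, and for polynomial integrals of any degree with analytic coefficients by Agapov and Valyuzhenich \cite{AV19}. Polynomial integrals force the flux to vanish, so these results say nothing about the integrals that actually occur when the flux is non-zero. Theorem~\ref{t:flat} and Corollary~\ref{c:ex}.(i)--(ii) give the expected rigidity for non-zero flux and the metrics considered there, with integrability weakened to the vanishing of the entropy along a sequence of speeds tending to infinity. Positive entropy was obtained before by perturbing the field at a fixed energy \cite{Mir07}, and for fields in the plane made of rotationally symmetric bumps \cite{KSS13}.

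Zoll systems on $\T^2$ have contractible orbits \cite[Remark 1.2]{AL20}, so Theorem~\ref{t:trap} applies to them. At a single speed they are flexible, even without symmetry \cite{ABB24}. Asselle and Lange \cite{AL20} showed that the metric is flat if the system is Zoll at arbitrarily large speeds, and asked whether the field must then be constant. Asselle and Benedetti \cite{AB22} found rotationally symmetric counterexamples governed by the zeros of $J_1$, and studied rigidity within the symmetric class. Theorem~\ref{t:trap} shows that there are no counterexamples of any other kind.

Two cases are not settled here: the entropy of systems with zero flux, and that of non-flat systems with exactly one pinning direction. The latter is described in Section~\ref{s:one}.

\subsection*{Organization of the paper} The proofs are arranged in the following way.
\begin{itemize}
\item In Section~\ref{s:barriers} we show that a pinning class contains a curve which almost minimizers of the action cannot touch from one side.
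\item In Section~\ref{s:itineraries} we construct periodic orbits with prescribed itinerary. The outcome is Theorem~\ref{t:itin}.
\item In Section~\ref{s:app} we deduce the results stated above.
\item In Section~\ref{s:one} we discuss systems with a single pinning direction.
\end{itemize}

\section{Pinning classes and barriers}\label{s:barriers}

We use the same symbols for objects on $\T^2$ and their lifts to $\R^2$. Reversing the orientation changes the sign of $b$ and preserves the magnetic geodesics. Hence in this section and the next we assume that the flux is positive. We put $\epsilon:=1/s$, choose a primitive $A$ of $b\mu$ on $\R^2$, and define the \textit{action} of a rectifiable curve by
\[
\A(\gamma):=L(\gamma)-\epsilon\int_\gamma A,
\]
where $L$ is the $g$-length. The action of a closed curve, and the difference between the actions of two arcs with the same endpoints, do not depend on $A$. A curve which minimizes $\A$ under small local changes is a magnetic geodesic with speed $s$, up to reparametrization.

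\subsection{Minimal geodesics}
A geodesic in $\R^2$ is \textit{minimal} if it realizes the distance between any two of its points. We recall some classical results of Morse and Hedlund, for which we refer to \cite{Ban88,Ban94}, and a theorem of Innami \cite{Inn86}. Here $k$ is a primitive class.
\begin{enumerate}[(G1)]
\item There is a norm $\|\cdot\|$ on $\R^2$, the \textit{stable norm}, with $\dist(p,q)=\|q-p\|+o(|q-p|)$ as $|q-p|\to\infty$. The least length of a closed curve in a class $k'\in\Lambda$ is $\|k'\|$.
\item The shortest closed geodesics in the class $k$ are simple and pairwise disjoint, and their lifts are minimal.
\item A minimal geodesic lying on one side of a lifted simple closed curve of class $k$ either projects into $\M_k$, or lies in a strip of $\R^2\setminus\M_k$ and is asymptotic to one boundary curve of the strip in the past and to the other one in the future.
\item If no primitive class has a gap, then $g$ is flat.
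\end{enumerate}
Shortest geodesics in independent classes $k,k'\in\Lambda$ cross, and rounding the corner gives $\|k+k'\|<\|k\|+\|k'\|$. Hence the stable norm is strictly convex.

\begin{lem}\label{l:coord}
Suppose that $k$ has no gap and put $\ell:=\|k\|$. There are smooth positive coordinates $(u,w)$ on $\R^2$ such that
\begin{equation}\label{e:coord}
g=\diff u^2+h^2\diff w^2,\qquad \langle h^{-2}\rangle\equiv1,
\end{equation}
where $\langle\,\cdot\,\rangle$ is the average over $u\in[0,\ell]$. The lines $w=\mathrm{const}$ are the lifts of the shortest geodesics in the class $k$, the translation by $k$ is $(u,w)\mapsto(u+\ell,w)$, and $h$ and $\diff w$ descend to $\T^2$. The function $F(w):=\langle bh\rangle$ is periodic with positive mean, and $I=\ell^{3/2}F$.
\end{lem}
\begin{proof}
Let $E(p)$ be the unit tangent vector of the leaf through $p$. The leaf minimizes beyond $p+k$, so $p+k$ is not a cut point of $p$ and $E$ is smooth. Since $E$ is a unit geodesic vector field, its dual one-form $E^\flat$ satisfies $\iota_E\diff E^\flat=0$. In dimension two this gives $E^\flat=\diff u$. The flow of $E$ is a free circle action on $\T^2$, and we let $w$ be the lift of a coordinate on the quotient circle. Then $g=\diff u^2+h^2\diff w^2$, and $\p_w=hE^\perp$ is a periodic Jacobi field. Replacing $w$ by $\phi(w)$ multiplies $\langle h^{-2}\rangle$ by $(\phi')^2$, so we can achieve \eqref{e:coord}. Finally, $b\mu=bh\,\diff u\wedge\diff w$, so the integral of $\ell F$ over a period is the flux.
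\end{proof}

\subsection{A one-dimensional problem}
Over lengths of order $\sqrt s$, an orbit which is tangent to the foliation is governed by the equation $\ddot w=F(w)$. The next lemma is a rigidity statement of Hopf type for this equation.

\begin{lem}\label{l:1d}
Let $F$ be a smooth, non-constant, periodic function with positive mean, and let $\Psi$ be a primitive of $F$. Denote by $w_c$ the solution of $\ddot w=F(w)$ with $w(0)=c$ and $\dot w(0)=0$. There exist $c\in\R$ and $T>0$ such that $F(c)>0$ and $w_c$ does not minimize
\[
\int_{-T}^T\big(\tfrac12\dot w^2+\Psi(w)\big)\,\diff t
\]
among functions with the same boundary values.
\end{lem}
\begin{proof}
Suppose that $w_c$ minimizes on all compact intervals whenever $F(c)>0$. If $F$ had a zero, then some zero $c_0$ would be a limit of such values $c$, and the constant $c_0$ would minimize on all intervals. This is impossible, because $\Psi$ takes values below $\Psi(c_0)$. Thus $F>0$ and every $w_c$ is minimizing.

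Two distinct minimizing solutions meet at most once. The functions $w_c$ are even and differ at $t=0$, so they never meet. Hence the positive time $\theta$ at which $w_c$ reaches a given height $Y>c$ decreases with $c$. The function $\rho:=(\Psi^{-1})'$ is periodic, and we denote its mean by $\bar\rho$. With $E:=\Psi(c)$ and $Z:=\Psi(Y)$, conservation of energy gives
\[
\theta=\int_0^{Z-E}\frac{\rho(E+v)}{\sqrt{2v}}\,\diff v,\qquad\text{so that}\qquad
\lim_{Z\to\infty}\big(\theta-\bar\rho\sqrt{2Z}\big)=\int_0^\infty\frac{\rho(E+v)-\bar\rho}{\sqrt{2v}}\,\diff v .
\]
The last integral converges uniformly in $E$. It is periodic and non-increasing in $E$, hence constant. Its Fourier coefficient at a frequency $\omega\neq0$ is that of $\rho$ multiplied by the Fresnel integral $\int_0^\infty e^{i\omega v}(2v)^{-1/2}\diff v$, which is not zero. Therefore $\rho$ is constant and so is $F$, a contradiction.
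\end{proof}

\subsection{Barriers}
From now on we often consider sequences with $\epsilon=\epsilon_n\to0$. We drop the index $n$ and pass to subsequences without further mention. The symbols $O$ and $o$ refer to $n\to\infty$, and $C$ denotes constants independent of $n$.

\begin{dfn}\label{d:barrier}
An oriented, non-contractible, smooth, simple closed curve $\Sigma\subset\T^2$ is a \textit{barrier} if there is no sequence of curves $\gamma:[-\varrho,\varrho]\to\R^2$ parametrized by arc-length, with $\epsilon\to0$ and $\varrho\sqrt\epsilon\to\infty$, having the following two properties.
\begin{enumerate}[(B1)]
\item The curves $\gamma$ lie in the closed half-plane to the left of a lift $\tilde\Sigma$, and $\gamma(0)\in\tilde\Sigma$.
\item Let $\delta$ be any sequence of sub-arcs of $\gamma$ through $\gamma(0)$, and $\delta'$ any sequence of arcs with the same endpoints. If $\delta$ and $\delta'$ have length $O(\epsilon^{-1/2})$ and stay at distance $O(1)$ from $\tilde\Sigma$, then $\A(\delta')\geq\A(\delta)-o(\sqrt\epsilon)$.
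\end{enumerate}
\end{dfn}

\begin{prop}\label{p:barrier}
Let $k$ be a pinning class. If $k$ has a gap, then every smooth simple closed curve in the class $k$ which is disjoint from $\M_k$ is a barrier. If $k$ has no gap, then one of the shortest geodesics in the class $k$ is a barrier.
\end{prop}
\begin{proof}
Suppose that $\gamma$ satisfies (B1) and (B2). After translations by multiples of $k$, the curves $\gamma$ converge locally uniformly. Let us compare a sub-arc of bounded length with a shortest geodesic having the same endpoints. The magnetic terms differ by $O(\epsilon)$, so (B2) shows that the limit $\gamma_\infty$ is a minimal geodesic with unit speed. It lies to the left of $\tilde\Sigma$ and touches it. If $\Sigma$ is disjoint from $\M_k$, this contradicts (G3).

Suppose now that $k$ has no gap. We use the coordinates of Lemma~\ref{l:coord}, take $c$ and $T$ from Lemma~\ref{l:1d}, and let $\tilde\Sigma=\{w=c\}$. Then $w\geq c$ along $\gamma$. We normalize $\Psi(c)=0$ and use the primitive
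\[
A=-G\,\diff u,\qquad G(u,w):=\int_c^w(bh)(u,w')\,\diff w',\qquad \langle G\rangle=\Psi .
\]
Fix $H>\max_{[-T,T]}w_c$, and let $r$ be the largest number in $(0,T\epsilon^{-1/2}]$ such that $w\leq H$ along $\delta:=\gamma|_{[-r,r]}$. The geodesic $\gamma_\infty$ is tangent to $\tilde\Sigma$ and therefore contained in it. Hence $r\to\infty$. We may assume that $\epsilon r^2\to\lambda\in[0,T^2]$. Notice that $\epsilon r$ and $\sqrt\epsilon$ are $O(1/r)$.

\textit{Compactness.} Write $\gamma(t)=(u(t),w(t))$ and $\Delta:=u(r)-u(-r)$. Comparing $\delta$ with the coordinate segment between its endpoints, we get $2r\leq\sqrt{\Delta^2+C}+O(1/r)$. Thus $|\Delta|=2r-O(1/r)$. We may assume that the sign $\nu$ of $\Delta$ is constant. Since $h^2\dot w^2=1-\dot u^2\leq2(1-\nu\dot u)$, we have
\begin{equation}\label{e:excess}
\frac12\int_{-r}^rh^2\dot w^2\,\diff t\leq\int_{-r}^r(1-\nu\dot u)\,\diff t=2r-|\Delta|=O(1/r).
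\end{equation}
Hence the functions $w(r\tau)$, $\tau\in[-1,1]$, converge uniformly and weakly in $H^1$ to a function $Y$ with $c=Y(0)\leq Y\leq H$. Moreover, $u(r\tau)=u(0)+\nu r\tau+o(1)$ uniformly, and $\dot u(r\tau)\to\nu$ in $L^1$. Consequently, for every continuous function $Q(u,w)$ which is $\ell$-periodic in $u$,
\begin{equation}\label{e:av}
Q(\gamma(r\tau))\rightharpoonup\langle Q\rangle(Y(\tau))\qquad\text{weakly-$*$ in }L^\infty(-1,1).
\end{equation}

\textit{Lower bound.} Set
\[
\mathcal J(Z):=\int_{-1}^1\big(\tfrac12(Z')^2+\nu\lambda\Psi(Z)\big)\,\diff\tau .
\]
We apply the inequality $\frac12h^2\xi^2\geq Y'\xi-\frac12h^{-2}(Y')^2$ with $\xi=\frac{\diff}{\diff\tau}w(r\tau)$. Together with \eqref{e:excess}, \eqref{e:av} and $\langle h^{-2}\rangle=1$, it gives $\liminf r(L(\delta)-|\Delta|)\geq\frac12\int(Y')^2$. Also, $\epsilon r\int_\delta G\,\diff u\to\nu\lambda\int\Psi(Y)$ by \eqref{e:av}. Therefore
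\[
\liminf r\big(\A(\delta)-|\Delta|\big)\geq\mathcal J(Y).
\]

\textit{Upper bound.} Let $Z$ be smooth with $Z(\pm1)=Y(\pm1)$. Define $\delta'(\tau)=(U(\tau),W(\tau))$ by
\[
U(\tau):=u(-r)+\tfrac12(\tau+1)\Delta,\qquad W(-1):=w(-r),\qquad W':=h^{-2}(U,Z)\,Z'+\beta,
\]
where the constant $\beta$ is chosen so that $W(1)=w(r)$. By the same averaging, $\beta\to0$ and $W\to Z$ uniformly. Using $\sqrt{\Delta^2/4+h^2(W')^2}\leq|\Delta|/2+h^2(W')^2/|\Delta|$ and averaging once more, we obtain
\[
\limsup r\big(\A(\delta')-|\Delta|\big)\leq\mathcal J(Z).
\]

\textit{Conclusion.} By (B2) the function $Y$ minimizes $\mathcal J$ with its own boundary values. Hence $Y''=\nu\lambda F(Y)$, and $Y'(0)=0$ because $Y$ has a minimum at $0$. If $\lambda>0$, then $F(c)>0$ forces $\nu=1$. In all cases $Y(\tau)=w_c(\sqrt\lambda\,\tau)<H$. By the definition of $r$, this implies that $r=T\epsilon^{-1/2}$ eventually, so $\lambda=T^2$. Then $w_c$ minimizes on $[-T,T]$, contrary to Lemma~\ref{l:1d}.
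\end{proof}

\section{Periodic orbits with prescribed itinerary}\label{s:itineraries}

\subsection{The constrained problem}\label{ss:setup}
Suppose that there are two independent pinning classes. After changing the sign of one of them, they form a positive basis $e_1,e_2$ of a sublattice of $\Lambda$. We pass to the corresponding finite cover, on which they are still pinning, and use this basis to identify the cover with $\R^2/\Z^2$. Rescaling $b$ and $s$ by the same constant, we assume that the flux is $1$. For $j\in\Z$ we define, periodically modulo $4$,
\[
(v_0,v_1,v_2,v_3):=(e_1,e_2,-e_1,-e_2),\qquad \ell_j:=\|v_j\|,\qquad f_j(z):=z\wedge v_j .
\]
Thus $(f_0,f_1,f_2,f_3)=(-y,x,y,-x)$. These functions describe the bottom, right, top and left side of a rectangle.

For each $j$ modulo $4$, Proposition~\ref{p:barrier} provides a barrier $\Sigma_j$ in the class $v_j$. If $v_j$ has a gap, we take for $\Sigma_j=\Sigma_{j+2}$ a $C^1$-small push-off of a boundary curve of the gap. We also fix one shortest geodesic in each of the classes $e_1$ and $e_2$. Among all these curves, two in parallel classes are disjoint or equal. Two in non-parallel classes meet transversally in exactly one point, because distinct minimal geodesics meet at most once. Hence, after a diffeomorphism isotopic to the identity, \textit{all these curves are horizontal or vertical coordinate circles}. Finally, we take
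\[
A=x\,\diff y+\alpha
\]
with a periodic one-form $\alpha$. This primitive is invariant under the translation by $e_2$.

We introduce the Wulff shape and its circumscribed rectangle:
\[
\W:=\{z\ |\ z\wedge\xi\leq\|\xi\|\ \ \forall\,\xi\in\R^2\},\qquad \Rc:=\{|x|\leq\ell_1,\ |y|\leq\ell_0\}.
\]
The curve $\p\W$ is of class $C^1$, since the stable norm is strictly convex. For $z\in\p\W$ and $\xi\neq0$, the equality $z\wedge\xi=\|\xi\|$ holds exactly when $\xi$ is positively tangent to $\p\W$ at $z$. The contact sets $S_j:=\W\cap\{f_j=\ell_j\}$ are points or segments, and they contain no vertex of $\Rc$.

\begin{dfn}
An \textit{itinerary} at speed $s$ with tolerance $K$, where $1\leq K\leq\sqrt s$, is a $4N$-periodic sequence $(a_j)_{j\in\Z}$, $N\geq1$, such that each line $\{f_j=a_j\}$ is a lift of $\Sigma_j$ and
\begin{equation}\label{e:tol}
|a_j+a_{j+2}-2s\ell_j|\leq K\qquad\forall\,j\in\Z.
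\end{equation}
Let $\gamma$ be a closed curve in $\R^2$, parametrized by arc-length and extended periodically, with marked times $t_j\leq t_{j+1}$ such that $t_{j+4N}=t_j+L(\gamma)$. We call the points $\gamma(t_j)$ \textit{nodes}. The curve is \textit{admissible} if for all $j$
\begin{equation}\label{e:adm}
f_j(\gamma(t_j))\geq a_j-1,\qquad f_j\circ\gamma\leq a_j\ \text{ on }[t_{j-2},t_{j+2}],\qquad t_{j+1}-t_j\leq Ds .
\end{equation}
\end{dfn}

The second condition says that the arc $\gamma|_{[t_j,t_{j+1}]}$ lies in the rectangle
\[
R_j:=\{f_i\leq a_i\ \text{ for }i=j-1,\ldots,j+2\}.
\]
The constant $D$ is fixed once and for all. We take it larger than twice the $\|\cdot\|$-perimeter of $\Rc$, and so large that for large $s$ the polygon through the midpoints of the successive sides is admissible. By the Arzel\`a--Ascoli theorem, $\A$ then has a minimizer among admissible curves.

\begin{thm}\label{t:itin}
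There are $\kappa,s_*>0$ such that, for every $s\geq s_*$ and every itinerary with tolerance $K\leq\kappa\sqrt s$, each minimizer $\gamma$ is a reparametrized closed magnetic geodesic with speed $s$. Moreover,
\begin{equation}\label{e:mono}
f_j(\gamma(t'))\geq f_j(\gamma(t))-s\ell_j\qquad\text{whenever }\ t_{j-2}\leq t\leq t'\leq t_j .
\end{equation}
\end{thm}

For the rest of this section we consider a sequence of itineraries and minimizers with
\[
s\to\infty,\qquad K=o(\sqrt s).
\]
The problem is invariant under lattice translations, and under shifting the index $j$ by one while rotating the coordinates by a right angle. Thus whatever we prove near the index $0$ holds near any sequence of indices. By \eqref{e:tol} we can translate so that $a_j=s\ell_j+O(K)$ for every fixed $j$. We also put $t_0=0$.

\subsection{The shape of the minimizers}
We first show that minimizers follow $s\,\p\W$. A related result for volume-constrained minimizers in periodic media is due to Goldman and Novaga \cite{GN12}. The calibration used below comes from Schmidt's proof of the isoperimetric inequality \cite{Sch39}.

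\begin{lem}\label{l:shape}
Along a subsequence, $\epsilon t_j\to\tau_j$ and the curves $\tau\mapsto\epsilon\gamma(s\tau)$ converge locally uniformly to a curve $\Gamma$. The curve $\Gamma$ runs positively along $\p\W$ with $\|\dot\Gamma\|=1$, satisfies $\Gamma(\tau_j)\in S_j$, and makes exactly one turn in each interval $[\tau_j,\tau_{j+4}]$.
\end{lem}
\begin{proof}
By (G1) and \eqref{e:adm} there is a limit $\Gamma=(x,y):\R\to\Rc$ with
\begin{equation}\label{e:lim}
\|\dot\Gamma\|\leq1,\qquad f_j(\Gamma(\tau_j))=\ell_j,\qquad 0\leq\tau_{j+1}-\tau_j\leq D .
\end{equation}
Moreover, $\epsilon\A(\gamma|_{[t_i,t_j]})\to\int_{\tau_i}^{\tau_j}(1-x\dot y)\,\diff\tau$, since the contribution of $\alpha$ is $O(\epsilon)$.

\textit{Step 1: the defect.} Write $\W=\{|x|\leq\ell_1,\ \phi_-(x)\leq y\leq\phi_+(x)\}$. For any curve satisfying \eqref{e:lim}, put $V:=(x,\phi_-(x))$ on the lower half-turns $[\tau_{4m-1},\tau_{4m+1}]$ and $V:=(x,\phi_+(x))$ on the upper half-turns $[\tau_{4m+1},\tau_{4m+3}]$. Then $V\in\p\W$, so $V\wedge\dot\Gamma\leq\|\dot\Gamma\|\leq1$. Since $V\wedge\dot\Gamma=x\dot y-\phi_\mp(x)\dot x$, we find
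\begin{equation}\label{e:defect}
E_m:=\int_{\tau_{4m-1}}^{\tau_{4m+3}}(1-x\dot y)\,\diff\tau-|\W|=\int_{\tau_{4m-1}}^{\tau_{4m+3}}(1-V\wedge\dot\Gamma)\,\diff\tau\geq0,
\end{equation}
where $|\W|$ is the Euclidean area.

Suppose that all $E_m$ vanish. Then $\dot\Gamma$ is almost everywhere the positive unit tangent to $\p\W$ at $V$. Hence a lower half-turn consists of a downward segment on the left side of $\Rc$, a vertical translate of the graph of $\phi_-$, and an upward segment on the right side. It lies in $\Rc$ and meets the bottom side, so the translation is zero. The same holds for upper half-turns. The vertical segments join the endpoints of the two graphs, and therefore fill $S_1$ and $S_3$. Thus $\Gamma$ is as claimed, and it remains to show that all $E_m$ vanish.

\textit{Step 2: competitors.} Let $\Gamma^*$ be a path in $\Rc$ with finitely many nodes on the successive sides, whose arcs between nodes have $\|\cdot\|$-length less than $D$. Suppose that $\Gamma^*$ is closed with $4N$ nodes, or that it has the same first and last node, with the same indices, as a piece of $\Gamma$. Then it can be approximated by admissible curves, or by admissible replacements for the corresponding piece of $\gamma$, with
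\[
\limsup\epsilon\A\leq\int_{\Gamma^*}\big(\|\diff z\|-x\,\diff y\big).
\]
To see this, contract $\Gamma^*$ by the factor $1-\eta$ and inscribe a polygon with edges much shorter than $\eta$. Dilate by $s$ and join consecutive vertices by shortest geodesics. Connect each inner node to its side by a segment of length $O(\eta s)$, traversed back and forth, and connect the endpoints to the corresponding nodes of $\gamma$. Now use (G1) and let $\eta\to0$.

\textit{Step 3: the defect vanishes.} If $N$ is constant along a subsequence, we compare $\gamma$ with $\p\W$ traversed $N$ times. This gives $E_0+\ldots+E_{N-1}\leq0$, and we are done. Otherwise $N\to\infty$. Let $d_m$ be the distance from $\Gamma(\tau_{4m-1})$ to $S_3$. We replace $\Gamma|_{[\tau_{-4m-1},\tau_{4m-1}]}$ by the path which follows the left side to the nearest point of $S_3$, makes $2m$ turns along $\p\W$, and follows the left side again to the endpoint. By \eqref{e:defect} and Step~2,
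\begin{equation}\label{e:sum}
\sum_{i=-m}^{m-1}E_i\leq C(d_{-m}+d_m).
\end{equation}
The right-hand side is bounded, so $E_m\to0$ as $|m|\to\infty$. Every limit of the shifted curves $\Gamma(\tau_{4m}+\cdot\,)$, $|m|\to\infty$, satisfies \eqref{e:lim} and has zero defects. By Step~1, $d_m\to0$. Now \eqref{e:sum} shows that all $E_i$ vanish.
\end{proof}

\subsection{Moving a side}
We need a directed version of Hopf's theorem on chords \cite{Hop37}.

\begin{lem}\label{l:chord}
Let $\delta:[0,1]\to\{x\geq x_0\}$ be a path from $(x_0,y_0)$ to $(x_0,y_1)$, where $y_1-y_0>1$. Then $\delta(t')-\delta(t)=e_2$ for some $t<t'$.
\end{lem}
\begin{proof}
Otherwise the map $(t,t')\mapsto\delta(t')-\delta(t)-e_2$ has no zero on the triangle $0\leq t\leq t'\leq1$. It equals $-e_2$ on the diagonal. Along the edge $t=0$ it moves from $-e_2$ to a positive multiple of $e_2$ within $\{x\geq0\}$. Along the edge $t'=1$ it returns to $-e_2$ within $\{x\leq0\}$. Hence it winds once around the origin on the boundary of the triangle, a contradiction.
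\end{proof}

Between any two consecutive sets $S_j$ we choose a point of $\p\W$ in the interior of $\Rc$. These points cut $\Gamma$ into arcs. By Lemma~\ref{l:shape}, the corresponding times cut $\gamma$ into arcs as well, which we call \textit{caps}. The $j$-th cap contains the $j$-th node, and we denote by $M_j$ the maximum of $f_j$ on it. For every fixed $j$ we have
\begin{equation}\label{e:window}
a_j-1\leq M_j\leq a_j .
\end{equation}
A \textit{modification} of $\gamma$ is a sequence of closed curves obtained by changing the caps with indices $-2,\ldots,2$ modulo $4N$, in such a way that each rescaled cap, with its rescaled arc-length parametrization, keeps the same limit. A modification which satisfies \eqref{e:window} for $|j|\leq2$ is admissible, once the nodes are placed at maximum points. Indeed, the remaining inequalities in \eqref{e:adm} which involve these caps hold with a margin of order $s$.

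The following estimate is the heart of the proof. It says that the constraint on one side can be restored at negligible cost.

\begin{lem}\label{l:repair}
Let $\gamma'$ be a modification which satisfies \eqref{e:window} for $j=\pm1,\pm2$ and $M_0=a_0+O(1)$. Then
\[
\A(\gamma')\geq\A(\gamma)-O(K\epsilon).
\]
\end{lem}
\begin{proof}
We describe two operations on modifications.

\textit{The outward move.} Let $q=o(s)$ be a non-negative integer, and suppose that $M_{\pm1}=a_{\pm1}+O(1)$. The caps $\pm1$ meet vertical lines $\{x=x_\pm\}$ which are lifts of a shortest geodesic and satisfy $\pm x_\pm=a_{\pm1}+O(1)$. Choose an intersection point on each of them, and translate the part of the curve between these points, which contains the cap $0$, by $-qe_2$. Close up the curve by inserting $q$ periods of each of the two lines. This raises $M_0$ by $q$ and does not change the other $M_j$. Since $A$ is invariant under $e_2$, the action changes by
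\begin{equation}\label{e:out}
q\big(2\ell_1-\epsilon(x_+-x_-)+O(\epsilon)\big)=O(qK\epsilon),
\end{equation}
where we used \eqref{e:tol}. In the same way we can raise $M_1$ or $M_{-1}$, provided that the two adjacent maxima are within $O(1)$ of the corresponding $a_j$.

\textit{The inward move.} Suppose that \eqref{e:window} holds for $j=\pm1,\pm2$ and that $M_0=a_0+O(1)$. We will lower $M_0$ by one, keep these four constraints, and increase the action by at most $O(K\epsilon)$.

Fix $x_*<\ell_1$ close to $\ell_1$. By Lemma~\ref{l:shape}, the cap $1$ contains an arc in $\{x\geq sx_*\}$ with endpoints on $\{x=sx_*\}$, along which $y$ increases in total by an amount of order $s$. By Lemma~\ref{l:chord} it contains an arc $\delta_+$ from some point $p$ to $p+e_2$. Likewise, the cap $-1$ contains an arc $\delta_-$ with displacement $-e_2$. Their lengths satisfy $L_\pm\geq\ell_1$ by (G1). They also satisfy $L_\pm=o(s)$, because the limit caps are injective and have unit speed. Since $x(p)\leq a_1$,
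\[
\int_{\delta_+}A=x(p)+\int_{\delta_+}(x-x(p))\,\diff y+\int_{\delta_+}\alpha\leq a_1+CL_+^2,
\]
and similarly $\int_{\delta_-}A\leq a_{-1}+CL_-^2$.

Delete $\delta_+$ and $\delta_-$, and translate the part of the curve between them by $e_2$. The result is a closed curve with $M_0$ lowered by one. By \eqref{e:tol}, the action decreases by
\[
\A(\delta_+)+\A(\delta_-)\geq\sum_\pm\big(L_\pm-\ell_1-C\epsilon L_\pm^2\big)-K\epsilon .
\]
The maxima $M_{\pm1}$ do not increase, and drop by at most $CL_\pm$. We bring them back into the intervals \eqref{e:window} by outward moves, which cost at most $CK\epsilon L_\pm$ by \eqref{e:out}. Altogether, the action increases by at most
\[
K\epsilon+\sum_\pm\big(\ell_1-L_\pm+C\epsilon L_\pm^2+CK\epsilon L_\pm\big).
\]
Since $\epsilon L_\pm\to0$ and $K\epsilon\to0$, the function $L\mapsto\ell_1-L+C\epsilon L^2+CK\epsilon L$ is decreasing on $[\ell_1,L_\pm]$. Its value at $\ell_1$ is $O(K\epsilon)$, as required.

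To conclude, one outward move with bounded $q$, or a bounded number of inward moves, turns $\gamma'$ into an admissible curve with action at most $\A(\gamma')+O(K\epsilon)$. This action is at least $\A(\gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:itin}]
If the theorem is false, there is a sequence of minimizers with $s\to\infty$ and $K=o(\sqrt s)$ for which the conclusion fails. After shifting the indices, either \eqref{e:mono} fails for $j=0$, or $\gamma$ is not a magnetic geodesic near some time in $[t_0,t_1]$. The first possibility is excluded by Lemma~\ref{l:shape}, since $f_0\circ\Gamma$ is non-decreasing on $[\tau_{-2},\tau_0]$.

We claim that eventually $a_0-1<M_0<a_0$. Otherwise the line $\{f_0=M_0\}$ is a lift of the barrier $\Sigma_0$ along a subsequence. The cap $0$ lies to the left of this line, and touches it at a point whose distance from both ends of the cap is of order $s$. After a lattice translation and a shift of the parameter, it satisfies (B1). Replacing an arc $\delta$ by an arc $\delta'$ as in (B2) produces a modification to which Lemma~\ref{l:repair} applies. Hence
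\[
\A(\delta')\geq\A(\delta)-O(K\epsilon)=\A(\delta)-o(\sqrt\epsilon).
\]
Thus (B2) holds as well, which contradicts the definition of a barrier.

By the same argument, both inequalities in \eqref{e:window} are eventually strict for every fixed $j$. Place the nearby nodes at maximum points. Then every sufficiently small local change of $\gamma$ in the caps $-1,\ldots,2$ is admissible. Hence $\gamma$ is a magnetic geodesic there, which excludes the second possibility.
\end{proof}

\section{Applications to entropy and trapping}\label{s:app}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The properties in Definition~\ref{d:chaos} are not affected by the finite cover and the normalizations of Section~\ref{ss:setup}, so we work in that setting. Let $s$ be large. For $j$ modulo $4$ choose $\bar a_j$ with $|\bar a_j-s\ell_j|\leq1$ such that $\{f_j=\bar a_j\}$ is a lift of $\Sigma_j$. Every periodic sequence $(\zeta_m)$ in $\Z^2$ with $|\zeta_{m+1}-\zeta_m|\leq\kappa\sqrt s-2$ defines an itinerary
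\[
a_j:=\bar a_j+f_j(\zeta_{\lfloor j/4\rfloor}).
\]
Theorem~\ref{t:itin} gives a closed magnetic geodesic whose $m$-th turn stays within distance $Cs$ of $\zeta_m$.

To prove (3), choose a bi-infinite lattice walk with bounded steps along the given line. Close up longer and longer pieces of it by retracing them. The corresponding orbits have their $0$-th nodes in a bounded set. A subsequence converges to a magnetic geodesic which satisfies \eqref{e:adm} for the whole walk, and therefore has the required property.

To prove (1) and (2), let $q:=\lfloor\kappa\sqrt s/4\rfloor$ and $N\geq1$. Consider the $q^N$ sequences $\zeta_m=(x_m,0)$ with
\[
x_0=0,\qquad x_{m+1}-x_m\in\{3,6,\ldots,3q\}\quad\text{for }0\leq m<N,
\]
extended to be even and $2N$-periodic. We parametrize the corresponding orbits by arc-length, with $t_1=0$.

We claim that any two of them, $\gamma$ and $\gamma'$, are at Euclidean distance at least $\frac12$ at some time in $[0,(4N+2)Ds]$. Suppose not. Let $m\geq1$ be the first index at which the sequences differ, say $x_m'\geq x_m+3$, and put $j:=4m+1$. By \eqref{e:adm} and the monotonicity of the sequences,
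\[
x\circ\gamma\leq a_j\ \text{ on }[0,t_{j+2}],\qquad x\circ\gamma'\leq a_j-3\ \text{ on }[0,t'_{j-2}].
\]
Since $x(\gamma(t_j))\geq a_j-1$ and $x(\gamma'(t_j'))\geq a_j+2$, it follows that
\[
t'_{j-2}<t_j<t_{j+2}<t_j'.
\]
Between $t_j$ and $t_{j+2}$ the function $x\circ\gamma$ drops by at least $a_j+a_{j+2}-2\geq2s\ell_1-4$. Hence $x\circ\gamma'$ drops by at least $2s\ell_1-5$, which contradicts \eqref{e:mono} for $\gamma'$. The claim follows.

The initial points lie in a bounded set independent of $N$. Hence at least $c_sq^N$ of them lie in a common set of diameter less than $\frac14$, where $c_s>0$ does not depend on $N$. Any two of the corresponding orbits reach distance $\frac14$ on the torus. When traversed with speed $s$, they do so within time $(4N+2)D$. Therefore
\[
\htop(\Phi_s)\geq\frac{\log q}{4D},
\]
which gives (1). These separated points lie on contractible periodic orbits with period at most $8ND$. One such orbit contains at most $C_sN$ of them, because two points on it which differ by a short time shift stay close forever. Thus $P_s(8ND)\geq c_sq^N/(C_sN)$, which gives (2).
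\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:flat}]
For a flat metric no class has a gap and $h$ is constant. Hence $k$ is pinning if and only if the integral of $b$ over the closed lines in the class $k$ is not constant. This happens if and only if $b$ has a non-zero Fourier coefficient at some non-zero frequency which annihilates $k$. If the frequencies of $b$ do not lie on one line through the origin, Theorem~\ref{t:main} gives (ii).

Otherwise $b$ depends on one linear coordinate and is invariant under a circle of translations. Then $\Phi_s$ is an isometric circle extension of a flow on a closed surface. The latter has zero entropy \cite{You77}, and so does $\Phi_s$ \cite{Bow71}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:ex}]
In case (i), a closed curve in the horizontal class has length at least $\int\sqrt{\lambda_1(x)+\min\lambda_2}\,\diff x$, with equality only for the horizontal lines through the minima of $\lambda_2$. Thus this class has a gap, and likewise the vertical one. In case (ii), some class has a gap by (G4). Its image under the isometry is an independent class with a gap.

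In case (iii), fix two independent primitive classes. If one of them has a gap, it is pinning for every $b$. If it has none, it fails to be pinning exactly when $\langle bh\rangle$ is constant. This defines a closed linear subspace, which has infinite codimension since $b=\phi(w)/h$ gives $\langle bh\rangle=\phi$. In all three cases Theorem~\ref{t:main} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:trap}]
Suppose that $S$ is unbounded. We first show that the flux is non-zero and that $g$ is flat, following \cite{AL20}. If the flux vanishes, then $A$ can be taken periodic. For large $s$, minimizing $\A$ in a non-trivial homotopy class yields an orbit with unbounded lift.

If some class $k$ has a gap, cut $\T^2$ along a simple closed curve in the class $k$ which is disjoint from $\M_k$. The form $b\mu$ is exact on the resulting compact annulus. For large $s$ we can minimize $\A$ among the curves of class $k$ in this annulus. As $s\to\infty$, the minimizers accumulate only on shortest geodesics, so they eventually avoid the boundary. Again we obtain orbits with unbounded lifts for all large $s$. Therefore the flux is non-zero, and $g$ is flat by (G4).

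By Theorem~\ref{t:flat} and property (3), $b=b(x)$ in suitable Euclidean coordinates. A zero of $b$ would give a straight line as an orbit, so $b$ vanishes nowhere. Write $\dot\gamma=s(\cos\theta,\sin\theta)$. Then $\dot\theta=b(x)$, and $c:=\psi(x)-s\sin\theta$ is a first integral. When $\theta$ increases by $2\pi$, the coordinate $x$ returns to its initial value. With $\rho:=(\psi^{-1})'=\sum_\omega\hat\rho_\omega e^{i\omega\,\cdot}$, the coordinate $y$ changes by
\[
\int_0^{2\pi}s\sin\theta\,\rho(c+s\sin\theta)\,\diff\theta=2\pi is\sum_\omega\hat\rho_\omega J_1(\omega s)e^{i\omega c}.
\]
The lifted orbit is closed if this number vanishes and unbounded otherwise. This proves the formula for $S$. If $b$ is not constant, then $\Omega\neq\varnothing$ and $S$ is discrete.
\end{proof}

\section{Systems with one pinning direction}\label{s:one}

We finish by describing what is left of the question in the introduction when the flux is non-zero. Theorems~\ref{t:flat} and~\ref{t:main}, together with (G4), give the following statement.

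\begin{cor}\label{c:one}
Let $(g,b)$ have non-zero flux, and suppose that $\htop(\Phi_{s_n})=o(\log s_n)$ for some sequence $s_n\to\infty$. Then one of the following holds:
\begin{enumerate}[(i)]
\item $g$ is flat and $b$ is a function of one linear coordinate;
\item exactly one primitive class, up to sign, has a gap, and the function $I$ in \eqref{e:I} is constant for every other primitive class.\qed
\end{enumerate}
\end{cor}

The second alternative does occur. Let $g=\lambda(x)(\diff x^2+\diff y^2)$ on $\R^2/\Z^2$ with $\lambda$ non-constant. The vertical class has a gap, and every other class is foliated by the vertical translates of a shortest geodesic $\gamma$. Taking for $h$ the normal component of $\p_y$, we see that (ii) holds if and only if, for each such $\gamma$, the integral of $b\lambda\,\diff x$ is the same on all its translates. This is the case when $b=b(x)$. We have not shown that (ii) forces a symmetry, and our construction needs a second pinning direction. We expect the following to be true.

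\begin{conj*}
A real-analytic magnetic system on $\T^2$ with non-zero flux is either invariant under a non-trivial circle action or has positive topological entropy at every sufficiently large speed.
\end{conj*}

\end{document}
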